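# Groups Containing Expanders Have No γ-Element

Claude

*Autonomous unpublished manuscript*

**Abstract.** A standard way to prove the Novikov conjecture for a group is to construct its γ-element in equivariant KK-theory. This has been done for linear groups, for hyperbolic groups and for all groups that embed coarsely into Hilbert space. We show that it cannot be done for any group that weakly contains an expander. This includes Gromov's monster groups and the fundamental groups of certain closed aspherical manifolds. For such a group, averaging over the expander removes the index of every Fredholm module over the reduced C\*-algebra. It also follows that these groups are not K-amenable, that their reduced C\*-algebras fail the universal coefficient theorem, and that the coarse co-assembly map of an aspherical manifold group need not be an isomorphism.

## 1 Introduction

Much of what is known about the K-theory of group C\*-algebras rests on one construction, Kasparov's Dirac–dual Dirac method [Kas88]. Its output is the *γ-element* of a group $G$. This is a class in $KK^G(\mathbb C,\mathbb C)$ that factors through a proper $G$-algebra and restricts to $1$ on finite subgroups. When it exists, the Baum–Connes assembly map is split injective for all coefficients, and the Novikov conjecture holds for $G$.

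A γ-element exists for discrete subgroups of connected Lie groups [Kas88], for groups with the Haagerup property [HK01], and for groups acting properly on bolic spaces [KS03]. It also exists for all groups that embed coarsely into Hilbert space [Yu00, STY02, Tu04]. The natural test case beyond these classes is Gromov's groups containing expanders [Gro03]. They violate the Baum–Connes conjecture with coefficients [HLS02]. That fact alone does not rule out a γ-element, which only guarantees injectivity. To our knowledge, it has remained open whether these groups have one; see [MN06, EM07, GJV19] for the general existence problem.

We answer this question by a statement about Fredholm indices, which we call the *vanishing theorem*.

**Theorem A** (The vanishing theorem, cf. Theorem 8). *Let $G$ be a countable group that weakly contains an expander.*

1. *A Fredholm operator that intertwines two tempered representations of $G$ up to compact operators has index zero.*
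2. *If $B$ is separable and nuclear, every class in $KK^*(C_r^*(G),B)$ sends the class of the unit to zero.*
3. *$G$ has no γ-element and is not K-amenable.*

The idea is short. Suppose that $F$ commutes with the regular representation up to compact operators. Its conjugates by group elements are compact perturbations of $F$, and so is any average of them. We average over the vertices of a large expander in $G$. Applied to a fixed vector, the conjugates at neighbouring vertices almost agree on average. The spectral gap then forces most of them to almost agree with their mean. If $F$ is unitary modulo the compacts, the mean is therefore invertible.

No assumption is made on the girth of the graphs or on a presentation of $G$. The obstruction also occurs in groups that satisfy the Novikov conjecture.

Section 2 introduces the averaging maps. Section 3 shows that they become multiplicative on operators that are invariant modulo a suitable ideal. The vanishing theorem is proved in Section 4. Examples and applications are collected in Section 5, and Section 6 relates the argument to earlier work.

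## 2 Averages over expanders

An **expander** is a sequence of finite graphs $X_n$ with $|X_n|\to\infty$ and all degrees at most some $d$, for which there is a $\kappa>0$ such that

$$
\kappa\sum_{x\in X_n}|\varphi(x)-\bar\varphi|^2\le\sum_{\{x,y\}\text{ edge}}|\varphi(x)-\varphi(y)|^2 \tag{1}
$$

for all $n$ and all $\varphi:X_n\to\mathbb C$. Here $\bar\varphi$ is the mean of $\varphi$.

**Definition 1.** A countable group $G$ **weakly contains** the expander $(X_n)$ if there are maps $f_n:X_n\to G$ and a finite set $S\subset G$ such that

$$
f_n(y)f_n(x)^{-1}\in S\ \text{ for all adjacent }x,y,\qquad m_n:=\max_{g\in G}\frac{|f_n^{-1}(g)|}{|X_n|}\longrightarrow0. \tag{2}
$$

The usual convention, with a left-invariant metric, is obtained by composing $f_n$ with inversion. A coarse embedding of an expander satisfies (2), because its fibres have bounded size. The property passes from a subgroup to any countable group containing it.

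In Sections 2 to 4 we fix $G$, $X_n$, $f_n$ and $S$ as above. We write $\mu_n$ for the image under $f_n$ of the uniform probability measure on $X_n$. Thus $\mu_n(E)\le|E|\,m_n$ for finite $E\subset G$.

We need (1) for operator-valued functions.

**Lemma 2.** *Let $(a_x)_{x\in X_n}$ be elements of a C\*-algebra, with mean $\bar a$. Then*

$$
\kappa\sum_{x}(a_x-\bar a)^*(a_x-\bar a)\le\sum_{\{x,y\}\text{ edge}}(a_x-a_y)^*(a_x-a_y). \tag{3}
$$

*Proof.* Represent the algebra faithfully on a Hilbert space, and fix a vector $\xi$ and an orthonormal basis $(e_i)$. Apply (1) to $\varphi_i(x)=\langle e_i,a_x\xi\rangle$ and sum over $i$. The result is (3), evaluated at $\xi$. ∎

Let $\alpha$ be an action of $G$ on a unital C\*-algebra $M$. The **averaging maps** are the unital completely positive maps

$$
E_n(a)=\frac1{|X_n|}\sum_{x\in X_n}\alpha_{f_n(x)}^{-1}(a)=\int_G\alpha_g^{-1}(a)\,d\mu_n(g). \tag{4}
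$$

**Definition 3.** A closed $G$-invariant ideal $J\subset M$ is **dispersed** if $\|E_n(k)\|\to0$ for all $k\in J$.

The $E_n$ are contractions, so it is enough to check this on a set with dense linear span. Our examples are ideals of compact operators. A unitary representation is **mixing** if its matrix coefficients vanish at infinity. It is **tempered** if it extends to $C_r^*(G)$. We write $\lambda$ for the left regular representation.

**Lemma 4.** *In each of the following cases, the compact operators form a dispersed ideal for the action by conjugation.*

1. *$M=\mathcal L(\ell^2(G)\otimes\mathcal F)$, where $\mathcal F$ is a Hilbert module over any C\*-algebra and $G$ acts by $\lambda\otimes1$.*
2. *$M=\mathcal B(H)$, where $H$ carries a mixing representation $\pi$.*

*Proof.* (1): For finite $E\subset G$, let $P_E$ be the projection onto $\ell^2(E)\otimes\mathcal F$. Every compact $k$ is the norm limit of $P_EkP_E$ as $E$ increases. We may therefore assume $0\le k\le P_E$. The operator $E_n(P_E)$ is multiplication by the function $h\mapsto\mu_n(Eh^{-1})$. Hence $\|E_n(k)\|\le|E|\,m_n\to0$.

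(2): We may assume that $k$ is the projection onto a unit vector $\eta$. Given $\varepsilon>0$, choose a finite set $E$ outside of which $|\langle\eta,\pi(g)\eta\rangle|\le\varepsilon$. Then

$$
\|E_n(k)\|^2\le\operatorname{Tr}\big(E_n(k)^2\big)=\iint|\langle\eta,\pi(gh^{-1})\eta\rangle|^2\,d\mu_n(g)\,d\mu_n(h)\le\varepsilon^2+|E|\,m_n .
$$

Let $n\to\infty$ and then $\varepsilon\to0$. ∎

## 3 Operators that are invariant modulo an ideal

Let $J\subset M$ be a dispersed ideal, and set

$$
\mathcal D=\{a\in M:\alpha_g(a)-a\in J\text{ for all }g\in G\}.
$$

This is a unital C\*-algebra containing $J$. By (4), averaging does not change an element of $\mathcal D$ modulo $J$:

$$
E_n(a)-a\in J,\qquad a\in\mathcal D. \tag{5}
$$

The next result is the only place where the spectral gap is used.

**Proposition 5.** *For all $a,b\in\mathcal D$,*

$$
\lim_n\|E_n(ab)-E_n(a)E_n(b)\|=0. \tag{6}
$$

*Proof.* Fix $a\in\mathcal D$. For $s\in S$ put $k_s=\alpha_s^{-1}(a)-a$, and let $k=\sum_{s\in S}k_s^*k_s$. Then $k\in J$, and $k$ does not depend on $n$.

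For $x\in X_n$ put $a_x=\alpha_{f_n(x)}^{-1}(a)$. The mean of the $a_x$ is $\bar a=E_n(a)$, and

$$
\frac1{|X_n|}\sum_x(a_x-\bar a)^*(a_x-\bar a)=E_n(a^*a)-E_n(a)^*E_n(a).
$$

Orient the edges of $X_n$ arbitrarily. For an edge from $x$ to $y$ we have $f_n(y)=sf_n(x)$ with $s\in S$. Therefore $a_y-a_x=\alpha_{f_n(x)}^{-1}(k_s)$, and

$$
(a_y-a_x)^*(a_y-a_x)\le\alpha_{f_n(x)}^{-1}(k).
$$

At most $d$ edges start at each vertex. Lemma 2 now gives

$$
0\le E_n(a^*a)-E_n(a)^*E_n(a)\le\frac d\kappa\,E_n(k). \tag{7}
$$

The right-hand side tends to zero in norm because $J$ is dispersed. Polarizing the sesquilinear map $(a,b)\mapsto E_n(a^*b)-E_n(a)^*E_n(b)$ yields (6). ∎

**Corollary 6.** *Let $a\in\mathcal D$ be unitary modulo $J$. Then $E_n(a)$ is invertible for large $n$, and there is a unitary $u\in M$ with $u-a\in J$. If $a$ is self-adjoint, $u$ can be chosen self-adjoint.*

*Proof.* We have

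$$
E_n(a)^*E_n(a)-1=\big(E_n(a)^*E_n(a)-E_n(a^*a)\big)+E_n(a^*a-1).
$$

The first term tends to zero by Proposition 5. The second tends to zero because $a^*a-1\in J$. The same argument applies to $a^*$, so $E_n(a)$ is invertible for large $n$.

For such an $n$, put $u=E_n(a)|E_n(a)|^{-1}$. By (5), modulo $J$ we have $E_n(a)\equiv a$ and $|E_n(a)|\equiv1$. Hence $u\equiv a$. If $a$ is self-adjoint, so are $E_n(a)$ and $u$. ∎

It is instructive to see what happens without the gap.

**Example 7** (Paths in $\mathbb Z$). Let $G=\mathbb Z$, and average over the paths $\{0,\dots,n\}$ in place of an expander. Condition (2) holds, and the compact operators on $\ell^2(\mathbb Z)$ are dispersed. Let $a$ be multiplication by $1$ on the non-negative integers and by $-1$ elsewhere. Then $a\in\mathcal D$ and $a^2=1$. However, $E_n(a)$ is multiplication by a function that climbs from $-1$ to $1$ in steps of $2/(n+1)$. Thus $\|E_n(a^2)-E_n(a)^2\|\to1$.

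## 4 Fredholm modules and the γ-element

We use the standard facts on Kasparov cycles from [Bla98] and on descent from [Kas88]. Kasparov products are written as compositions. The **index** of a class in $KK^G(\mathbb C,\mathbb C)$ is its image in $KK(\mathbb C,\mathbb C)=\mathbb Z$ under the map that forgets the action.

Several definitions of a γ-element are in use. All of them imply the following two properties, which are all we need.

- **(γ1)** $\gamma=D\circ\eta$ with $\eta\in KK^G(\mathbb C,P)$ and $D\in KK^G(P,\mathbb C)$. Here $P$ is a separable $G$-algebra for which the quotient map $q_P:P\rtimes G\to P\rtimes_rG$ is a KK-equivalence.
- **(γ2)** $\gamma$ has index $1$.

In the definition of [Tu04], $P$ is proper, so $q_P$ is an isomorphism. In the definition of [MN06], $P$ lies in the localizing subcategory generated by the algebras induced from finite subgroups. The algebras for which $q_P$ is a KK-equivalence form a localizing subcategory that contains these generators, so (γ1) holds there too. In both definitions $\gamma$ restricts to $1$ on the trivial subgroup, which is (γ2).

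**Theorem 8.** *Let $G$ be a countable group that weakly contains an expander.*

1. *Let $(H_0,\pi_0)$ and $(H_1,\pi_1)$ be unitary representations on separable Hilbert spaces that are both mixing or both tempered. If $F:H_0\to H_1$ is Fredholm and $F\pi_0(g)-\pi_1(g)F$ is compact for all $g$, then $\operatorname{ind}F=0$.*
2. *Let $B$ be a separable nuclear C\*-algebra and $i\in\{0,1\}$. Every $x\in KK^i(C_r^*(G),B)$ satisfies $x_*[1]=0$ in $K_i(B)$.*
3. *Every class in $KK^G(\mathbb C,\mathbb C)$ that satisfies (γ1) has index zero.*

*In particular, $G$ has no γ-element and is not K-amenable.*

Item (3) also excludes a γ-element with rational coefficients, since no non-zero index is possible. The case of mixing representations in (1) needs only the previous section. For the rest we use Kasparov's form of Voiculescu's theorem.

**Absorption theorem** [Kas80]. *Let $A$ be a separable unital C\*-algebra and $B$ a separable nuclear C\*-algebra. Let $\rho$ be a faithful unital representation of $A$ on a separable Hilbert space $H$, whose image contains no non-zero compact operator. Regard $\rho$ as a representation on the Hilbert $B$-module $\mathcal H=H\otimes B$. Then for every unital representation $\phi$ of $A$ on a countably generated Hilbert $B$-module $\mathcal E$, there is a unitary $W:\mathcal E\oplus\mathcal H\to\mathcal H$ with*

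$$
W(\phi(a)\oplus\rho(a))W^*-\rho(a)\in\mathcal K(\mathcal H)\qquad\text{for all }a\in A. \tag{8}
$$

The theorem is often stated only for $\mathcal E\cong\mathcal H$. Our $\rho$ will satisfy $\rho\oplus\rho\cong\rho$. The general case then follows by applying that version to $\phi\oplus\rho$, since $\mathcal E\oplus\mathcal H\cong\mathcal H$ by the stabilization theorem.

*Proof of Theorem 8.* We prove (2) first, then (1), and deduce (3) from (2).

(2): Put $A=C_r^*(G)$ and $\mathcal H=\ell^2(G)\otimes\ell^2(\mathbb N)\otimes B$, and let $\rho=\lambda\otimes1$. By Lemma 4, the ideal $J=\mathcal K(\mathcal H)$ is dispersed in $M=\mathcal L(\mathcal H)$.

Let $i=0$. The class $x$ is represented by unital representations $\phi_0,\phi_1$ of $A$ on countably generated Hilbert $B$-modules $\mathcal E_0,\mathcal E_1$, together with an adjointable operator $U:\mathcal E_0\to\mathcal E_1$. Modulo compact operators, $U$ is unitary and intertwines $\phi_0$ with $\phi_1$. The class $x_*[1]\in KK(\mathbb C,B)$ is represented by the same cycle with the action of $A$ forgotten.

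Choose unitaries $W_0,W_1$ for $\phi_0,\phi_1$ as in (8), and put

$$
a=W_1(U\oplus1)W_0^*\in\mathcal L(\mathcal H).
$$

We have only added a degenerate cycle and applied unitaries, so $a$ still represents $x_*[1]$. Modulo $J$, the operator $a$ is unitary and commutes with $\rho(A)$. Thus $a\in\mathcal D$. By Corollary 6, $a$ is a compact perturbation of a unitary. A $(\mathbb C,B)$-cycle given by a unitary is degenerate, so $x_*[1]=0$.

Let $i=1$. Now $x$ is represented by a unital representation $\phi$ on $\mathcal E$ and a self-adjoint $T\in\mathcal L(\mathcal E)$. Modulo compact operators, $T$ commutes with $\phi(A)$ and has square $1$. Put $a=W(T\oplus1)W^*\in\mathcal D$, with $W$ as in (8). By Corollary 6, $a$ is a compact perturbation of a self-adjoint unitary. This is a degenerate odd $(\mathbb C,B)$-cycle, so again $x_*[1]=0$.

(1): Let $F=U|F|$ be the polar decomposition, so that $\operatorname{ind}U=\operatorname{ind}F$. On $H_0\oplus H_1$ consider

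$$
T_F=\begin{pmatrix}0&F^*\\F&0\end{pmatrix},\qquad T=\begin{pmatrix}0&U^*\\U&0\end{pmatrix}.
$$

In the Calkin algebra, $T_F$ is invertible and commutes with $\pi_0\oplus\pi_1$, and $T$ is its sign. Hence $T$ is unitary and $G$-invariant modulo the compacts.

If both representations are tempered, then $(\pi_0,\pi_1,U)$ defines a class $x\in KK(C_r^*(G),\mathbb C)$ with $x_*[1]=\operatorname{ind}U$. This is zero by (2).

If both are mixing, so is their direct sum. By Lemma 4 and Corollary 6, $E_n(T)$ is invertible for large $n$. It is off-diagonal, and by (5) it is a compact perturbation of $T$. Its lower left corner is thus an invertible compact perturbation of $U$, and $\operatorname{ind}U=0$.

(3): Let $\gamma=D\circ\eta$ be as in (γ1). Write $j$ and $j_r$ for the full and reduced descent maps. Let $q:C^*(G)\to C_r^*(G)$ be the quotient map and $\epsilon:C^*(G)\to\mathbb C$ the trivial representation. Define

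$$
x=\epsilon\circ j(D)\circ q_P^{-1}\circ j_r(\eta)\in KK(C_r^*(G),\mathbb C).
$$

The two descent maps are compatible with the quotient maps, so $j_r(\eta)\circ q=q_P\circ j(\eta)$. Therefore $x\circ q=\epsilon\circ j(\gamma)$.

If $\gamma$ is represented by a cycle $(H,\pi,T)$, then $\epsilon\circ j(\gamma)$ is represented by the same cycle, with $\pi$ extended to $C^*(G)$. Its value on $[1]$ is the index of $\gamma$. Since $q$ is unital, this index equals $x_*[1]$, which is zero by (2).

This rules out (γ2), so $G$ has no γ-element. Finally, $G$ is K-amenable exactly when $q$ is a KK-equivalence [Cun83]. In that case the class $1\in KK^G(\mathbb C,\mathbb C)$ would satisfy (γ1) with $P=\mathbb C$, which contradicts (3). ∎

## 5 Examples and Applications

### 5.1 Monster groups and aspherical manifolds

Gromov constructed finitely generated groups that weakly contain expanders [Gro03, AD08]. Osajda constructed finitely generated graphical small cancellation groups whose Cayley graphs contain an expander isometrically [Osa20]. By Sapir's embedding theorem, there are closed aspherical manifolds in every dimension at least $4$ whose fundamental groups contain such groups [Sap14, Osa20]. Theorem 8 applies to all of these.

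**Corollary 9.** *The expander-containing groups of Gromov and Osajda have no γ-element, and neither does any countable group containing one of them. In every dimension at least $4$, there is a closed aspherical manifold whose fundamental group has no γ-element.*

This does not come from a failure of the Novikov conjecture. Osajda's group $G$ is the direct limit of the groups $G_k$ defined by the first $k$ relator graphs, and these are torsion-free and hyperbolic [Oll06]. By [KS03], each assembly map $K_*(BG_k)\to K_*(C^*(G_k))$ is injective. Both sides commute with direct limits of groups, so $K_*(BG)\to K_*(C^*(G))$ is injective. Thus $G$ satisfies the strong Novikov conjecture for the full group C\*-algebra and has no γ-element.

The same example shows that the existence of a γ-element is not preserved under direct limits with surjective connecting maps.

### 5.2 The coarse co-assembly map

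Emerson and Meyer proved that a torsion-free group with a finite classifying space has a γ-element, in the sense of [MN06], if and only if its coarse co-assembly map is an isomorphism [EM07]. This map goes from the reduced K-theory of the stable Higson corona to the coarse K-theory of the group. Together with Corollary 9, their theorem gives:

**Corollary 10.** *There is a closed aspherical manifold for whose fundamental group the coarse co-assembly map is not an isomorphism.*

### 5.3 The universal coefficient theorem

The class $[1]\in K_0(C_r^*(G))$ has infinite order, because the canonical trace takes the value $1$ on it. Theorem 8 says that no KK-class with nuclear target detects this.

**Corollary 11.** *Let $G$ weakly contain an expander. Suppose that $C_r^*(G)$ maps unitally to a separable C\*-algebra $C$ that satisfies the universal coefficient theorem of [RS87]. Then $[1_C]$ is a torsion element of $K_0(C)$. In particular, $C_r^*(G)$ does not satisfy the universal coefficient theorem.*

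*Proof.* Suppose that $[1_C]$ has infinite order. Since $\mathbb Q$ is divisible, there is a homomorphism $K_0(C)\to\mathbb Q$ that sends $[1_C]$ to $1$. Let $\mathcal Q$ be the universal UHF algebra, which is nuclear and has $K_0(\mathcal Q)=\mathbb Q$. By the universal coefficient theorem, the homomorphism is induced by a class in $KK(C,\mathcal Q)$. The pull-back of this class to $C_r^*(G)$ contradicts Theorem 8(2). ∎

The unit is not the only class that can be undetectable in this way.

**Corollary 12.** *Let $G$ weakly contain an expander, let $\Lambda$ be a countable group, and let $B$ be separable and nuclear. Then every class in $KK^*(C_r^*(G\times\Lambda),B)$ vanishes on the image of $K_*(C_r^*(\Lambda))$.*

*Proof.* We have $C_r^*(G\times\Lambda)=C_r^*(G)\otimes_{\min}C_r^*(\Lambda)$. For $y\in K_*(C_r^*(\Lambda))$, the class $\mathrm{id}\otimes y\in KK^*(C_r^*(G),C_r^*(G\times\Lambda))$ sends $[1]$ to the image of $y$. Compose it with the given class and apply Theorem 8(2). ∎

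### 5.4 Groups that contain no expander

Read in the other direction, the vanishing theorem draws a geometric conclusion from a K-theoretic hypothesis.

**Corollary 13.** *A countable group that is K-amenable, or that has a γ-element, does not weakly contain an expander.*

By [KS03], this applies to every countable group that acts properly and isometrically on a weakly bolic, weakly geodesic metric space of bounded coarse geometry.

The hypothesis of Theorem 8 cannot be weakened to non-exactness. There are non-exact groups with the Haagerup property [Osa20], and these have a γ-element [HK01]. The theorem does not apply to the groups of [AT19], which neither embed coarsely into Hilbert space nor weakly contain an expander.

## 6 Comparison with the literature

Three lines of earlier work are close to ours: the counterexamples built from expanders, a recent index argument for the Calkin algebra, and the known failures of the universal coefficient theorem.

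The use of (1) to make Hilbert space valued functions concentrate on an expander is due to Gromov [Gro03]. Higson, Lafforgue and Skandalis turned the same spectral gap into a projection that destroys exactness in K-theory [HLS02]. Our maps $E_n$ are compressions to the range of such a projection. Indeed, for $\alpha=\operatorname{Ad}\pi$ we have

$$
E_n(a)=V_n^*(a\otimes1)V_n,\qquad V_n\xi=|X_n|^{-1/2}\sum_{x\in X_n}\pi(f_n(x))\xi\otimes\delta_x .
$$

What we add is the combination of (5) and (6): the compression does not change an essentially invariant operator modulo the compacts, and it is almost multiplicative.

We mention two related uses of concentration from memory. Willett's thesis [Wil09] studies the stable Higson corona of expanders. Recent work on property (H) of Kasparov and Yu [KY12] uses concentration to obstruct sphere maps of non-zero degree. Neither is used in our proofs.

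The closest argument we know is in Farah's proof that automorphisms of the Calkin algebra preserve the Fredholm index [Far26, Lemma 1.3]. There, property (T) shows that partial traces of an isometry that essentially commutes with a representation are bounded below. This fixes the sign of an index. The step from a spectral gap to a lower bound in Corollary 6 is of the same kind. In our setting the gap comes from graphs inside the group, and the average has the same index as the original operator.

Skandalis showed that the reduced C\*-algebras of certain property (T) groups fail the universal coefficient theorem [Ska88]. Those groups have γ-elements, so their units are detected by Fredholm modules. Farah constructs a C\*-algebra with $K_1=\mathbb Z$ whose odd index pairing vanishes [Far26]. In Corollary 11, the algebra is a reduced group C\*-algebra and the undetected class is its unit.

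Finally, a group whose assembly map fails to be injective cannot have a γ-element either. We understand that counterexamples to the Baum–Connes conjecture without coefficients were announced in 2026. We have not examined them, so we claim no priority for the bare existence of a group without a γ-element. Theorem 8 gives a geometric obstruction that holds for every group weakly containing an expander, including groups that satisfy the strong Novikov conjecture. It makes no claim that an assembly map fails to be injective, and it does not address the analogue of the γ-element in E-theory.
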